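\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfg}{\mathsf g}
\newcommand{\sfR}{\mathsf R}
\newcommand{\ep}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\diam}{diam}

\title{Macroscopic loops in the loop $O(n)$ model\\ on both sides of $n=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the loop $O(n)$ model, a family of disjoint cycles of the hexagonal lattice receives a weight $n$ per cycle and $x$ per edge. According to Nienhuis, loops should appear at every scale whenever $0<n\le2$ and $x\ge x_c(n)=1/\sqrt{2+\sqrt{2-n}}$. The existing results in this direction require $n\ge1$.

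We prove that the model has macroscopic loops, uniformly in the boundary conditions, and a unique Gibbs measure, for all $(n,x)$ in an open neighbourhood of the segment $\{1\}\times(1/\sqrt3,\sqrt3)$. This gives the first such result for $n<1$, and the first open set of such parameters with $x<1/\sqrt2$. It also gives Russo--Seymour--Welsh estimates for the antiferromagnetic Ising model on the triangular lattice when $-\frac14\log3<\beta<0$. The proof is an induction on scales in which crossing estimates yield mixing and mixing yields crossing estimates. Its main tool is an expansion that removes the loop weights scale by scale and has nonnegative terms whatever the sign of $n-1$.
\end{abstract}

\section{Introduction}

\subsection{Historical background}

The loop $O(n)$ model goes back to Domany, Mukamel, Nienhuis and Schwimmer \cite{DMNS}, who proposed it as a graphical counterpart of the spin $O(n)$ model. Its special cases include the self-avoiding walk, the Ising model, critical percolation and random Lipschitz functions; see the survey \cite{PS}.

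Embed the hexagonal lattice $\bbH$ so that its faces, called \emph{hexagons}, are centred at the vertices of the triangular lattice $\bbT=\mathbb Z+e^{i\pi/3}\mathbb Z$. A \emph{loop configuration} is a set of edges of $\bbH$ in which all degrees are even, and its finite components are \emph{loops}. Fix $n,x>0$, a finite set of edges $E$ and a loop configuration $\xi$. On configurations that agree with $\xi$ off $E$, put
\[
\bbP^\xi_{E,n,x}(\omega)\ \propto\ x^{|\omega\cap E|}\,n^{\#\{\text{loops of $\omega$ meeting }E\}}.
\]
A \emph{Gibbs measure} is a law on loop configurations with these conditional distributions.

Nienhuis \cite{Nie} predicted that, for $0<n\le2$, loops are short when $x$ is below
\[
x_c(n):=\frac1{\sqrt{2+\sqrt{2-n}}},
\]
and occur at all scales from this value on. Let $\Lambda_k$ be the ball of radius $k$ around $0$ in the graph $\bbT$, and $A_k$ the set of edges bordering a hexagon of $\Lambda_{2k}\setminus\Lambda_k$. We say that the model has \emph{macroscopic loops} if there is $c>0$ such that, for all $k>1$ and all $\xi$,
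\begin{equation}\label{eq:main}
c\le\bbP^\xi_{A_k,n,x}[\text{some loop in $A_k$ surrounds }0]\le1-c.
\end{equation}
The following is known.
\begin{itemize}
\item For $n=1$ the loops are the interfaces of the Ising model on $\bbT$, with $x=e^{-2\beta}$. Positive association gives \eqref{eq:main} for $1/\sqrt3\le x\le1$; see \cite{Tas,DGPS}.
\item Duminil-Copin, Glazman, Peled and Spinka \cite{DGPS} proved \eqref{eq:main} for $n\in[1,2]$ and $x=x_c(n)$. They also found a positively associated representation for $n\ge1$, $nx^2\le1$, and showed that in this region either \eqref{eq:main} or exponential decay holds.
\item For $n=2$, loops at all scales were obtained at $x=1$ by Glazman and Manolescu \cite{GM}, and for $1/\sqrt2\le x\le1$ by Glazman and Lammers \cite{GL}.
\item Crawford, Glazman, Harel and Peled \cite{CGHP} proved \eqref{eq:main} near $n=x=1$, subject to $n\ge1$ and $nx^2\le1$. For $n=1$ and $1<x\le\sqrt3$ they found a loop of macroscopic diameter, and left open whether it can be confined to an annulus.
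\item The largest region is due to Glazman, Harel and Zelesko \cite{GHZ}. For $n\in[1,2]$ and $1/\sqrt2\le x\le1$, every translation-invariant Gibbs measure has infinitely many loops around each face, and \eqref{eq:main} follows if also $nx^2\le1$.
\item Without positive association, Beffara and Gayet \cite{BG} proved the box-crossing property for the Ising model at small $|\beta|$. They work on the Union-Jack lattice, indicate that the proof adapts to $\bbT$, and ask whether it extends beyond the perturbative regime.
\end{itemize}
We know of no result on macroscopic loops for $0<n<1$, a problem listed in \cite{PS}. For a different model, the self-dual random-cluster model on $\mathbb Z^2$ with $q<1$, a recent preprint \cite{OAI} establishes convergence of interfaces using a boundary observable.

\subsection{Main results for the loop $O(n)$ model}

Our main result extends the conclusion of \cite[Theorem 1]{DGPS} to an open set of parameters that crosses the line $n=1$.

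\begin{theorem}\label{thm:main}
For every $x_0\in(1/\sqrt3,\sqrt3)$ there exist $\ep,c>0$ such that \eqref{eq:main} holds whenever $|n-1|\le\ep$ and $|x-x_0|\le\ep$. For these parameters there is exactly one Gibbs measure, and under it every hexagon is almost surely surrounded by infinitely many loops.
\end{theorem}

The theorem is new in four regimes.
\begin{itemize}
\item It covers loop weights $n<1$.
\item For $n>1$ it goes below the threshold $x=1/\sqrt2$ of \cite{GHZ}, where only the curve $x=x_c(n)$ had been treated. The new region accumulates at the critical point $(1,x_c(1))$.
\item For $n>1$ it gives \eqref{eq:main} and uniqueness at points with $nx^2>1$, including points with $x>1$.
\item For $n=1$ it gives \eqref{eq:main} on the whole interval $1<x<\sqrt3$. This answers the questions of \cite{CGHP,BG} on $\bbT$ for $-\frac14\log3<\beta<0$.
\end{itemize}

\begin{remark}
The result is perturbative in $n$, and we do not compute $\ep$. It does not contain the results of \cite{DGPS,GHZ}, and it does not settle Nienhuis' prediction for $n$ far from $1$. The restriction on $x_0$ is used only in Lemma~\ref{lem:ising}.
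\end{remark}

\subsection{The spin representation}

From now on, distances and diameters refer to the sup norm of the plane. Write $B_r(z)$ for the set of hexagons with centre within distance $r$ of $z$, and $B_r:=B_r(0)$. Write $U^r$ for the $r$-neighbourhood of $U$. A rectangle is identified with the hexagons centred in it. All our constructions have margins that absorb the rounding.

A spin configuration $\sigma\in\{-1,1\}^\bbT$ defines the loop configuration $\omega(\sigma)$ of edges separating opposite spins. We shall need to switch off the weight of some large loops. A \emph{weight} is a function $w$ from the cycles of $\bbH$ to $\{1,n\}$, and $\cW_r$ is the set of weights equal to $n$ on all cycles of diameter at most $r$. For $G\subset\bbT$ finite and $\sigma$ equal to $\tau$ off $G$, put
\[
\mu^\tau_{G,w}(\sigma)\ \propto\ x^{\#\{\text{edges of $\omega(\sigma)$ bordering }G\}}\prod_{\text{loops $L$ of $\omega(\sigma)$ bordering }G}w(L).
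\]
For $w\equiv n$ this is the spin representation of \cite{DGPS}, and we then omit $w$. If $\bbT\setminus G$ is connected, its image under $\omega$ is the loop $O(n)$ measure on the edges bordering $G$.

Three properties will be used without comment. The measures are covariant under $\sigma\mapsto-\sigma$. Conditioning on the spins outside $G'\subset G$ gives a measure of the same form on $G'$. Finally, at most $6|G|$ edges and loops border $G$. Hence every configuration has probability at least $e^{-C|G|}$ (\emph{finite energy}), and moving $(n,x)$ from $(1,x_0)$ by at most $\ep$ changes probabilities by a factor at most $e^{C\ep|G|}$.

\begin{theorem}\label{thm:spin}
For every $x_0\in(1/\sqrt3,\sqrt3)$ there exist $\ep,c>0$ such that, if $|n-1|\le\ep$ and $|x-x_0|\le\ep$, then:
\begin{itemize}
\item for all $\rho\ge100$ and all $\tau$,
\[
\mu^\tau_{B_{1.05\rho}\setminus B_\rho}[\text{a circuit of pluses in $B_{1.05\rho}\setminus B_\rho$ surrounds }0]\ge c;
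\]
\item for all large $\rho$, all $\tau,\tau'$ and all events $\cA$ depending on the spins in $B_\rho$,
\[
\big|\mu^\tau_{B_{2\rho}}[\cA]-\mu^{\tau'}_{B_{2\rho}}[\cA]\big|\le\tfrac12.
\]
\end{itemize}
\end{theorem}

The two items are proved together. Crossing estimates below scale $\rho$ bound the number of loops at each of those scales. Since $n$ is close to $1$, this makes distant regions almost independent. Almost-independence and symmetry then give a crossing estimate at scale $\rho$ with an \emph{absolute} constant, so nothing is lost from one scale to the next.

The last step follows the strategy of Beffara and Gayet \cite{BG}. We control crossings of arbitrary quads inductively, much as in the condition of Kemppainen and Smirnov \cite{KS}, and use smaller scales to glue paths. We combine this with Smirnov's reflection argument, as presented in \cite{Wer}.

Two further ideas are needed. First, the expansion $n=1+(n-1)$ used in \cite{CGHP,GHZ} has negative terms when $n<1$. We instead sum over the spins of a box before expanding, which leaves a nonnegative remainder that is uniformly small. Second, we state the crossing step in multiplicative form. At $n=1$ it can then be started from finite energy alone, with no initial crossing estimate.

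\paragraph{Organization.} Section~\ref{sec:quads} introduces the quantity on which the induction runs and derives gluing estimates from it. Section~\ref{sec:mix} proves mixing. Section~\ref{sec:proof} closes the induction and proves Theorems~\ref{thm:main} and~\ref{thm:spin}.

\section{Quads and gluing of crossings}\label{sec:quads}

Let $\mu=\mu^\tau_{G,w}$. A hexagon is \emph{free} if it lies in $G$, and \emph{open} if it is free and has spin $+1$.

A \emph{quad} is a finite connected set $\Omega$ of hexagons with connected complement, together with four corners on its boundary cycle, each belonging to a single hexagon of $\Omega$. The corners cut the boundary into closed arcs $I,P,O,Q$, in this cyclic order. We write $P\lr Q$ if a path of open hexagons of $\Omega$ touches both $P$ and $Q$, and similarly for other sets. A boundary edge is \emph{wired} if the hexagon on its outer side is not free and has spin $+1$. We use three standard facts of planar topology.
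\begin{itemize}
\item[(T1)] Either $P\lr Q$, or a path of non-open hexagons of $\Omega$ joins $I$ to $O$, but not both.
\item[(T2)] Let $\alpha\subset\Omega$ be connected and touch $P$ and $Q$ but not $O$. The component of $\Omega\setminus\alpha$ touching $O$ is a quad, whose arcs are an arc along $\alpha$, a part of $P$, the arc $O$, and a part of $Q$.
\item[(T3)] Among the crossings of a given sign between two opposite arcs, the one closest to a third arc can be found by revealing only its spins and the spins on that side of it.
\end{itemize}

Fix $\rho\ge100$ and a point $z$. Let $\Omega_\rho$ be the set of hexagons joined to $I$ by a path in $\Omega\cap B_{1.05\rho}(z)$, and put $\Omega^*:=\Omega_\rho\setminus B_\rho(z)$. Call $(\Omega,\tau)$ \emph{admissible at scale $\rho$} if, for some $z$,
\begin{itemize}
\item all hexagons touching $I$ lie in $B_\rho(z)$;
\item no hexagon of $\Omega_\rho$ touches $O$;
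\item $\tau=+1$ on every hexagon outside $\Omega$ that is adjacent to $\Omega^*$.
\end{itemize}
The central quantity of the paper is
\[
\sfc(\rho):=\inf\mu^\tau_{\Omega^*,w}[P\lr Q],
\]
where the infimum runs over admissible pairs, their centres $z$, and $w\in\cW_\rho$. The open path is thus required to lie in $\Omega^*$.

A path from $I$ to $O$ must leave $B_{1.05\rho}(z)$, and it stays in $\Omega_\rho$ until it does. Hence (T1) gives:
\begin{equation}\label{eq:circ}
\begin{gathered}
\text{every circuit around $z$ in $B_{1.05\rho}(z)\setminus B_\rho(z)$}\\
\text{contains a path in $\Omega^*$ from $P$ to $Q$.}
\end{gathered}
\end{equation}
In particular $\sfc(\rho)\ge e^{-C\rho^2}$ by finite energy.

Say that $\alpha\subset\Omega$ is \emph{$R$-sheltered} if every hexagon joined to $\alpha$ by a path in $\Omega$ of diameter at most $R$ is free, does not touch $O$, and has all its edges in $P\cup Q$ wired. For $r\ge100$, set
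\[
\sfg(r,R):=1-\prod_{j\ge1:\ 2^jr\le R/4}\big(1-\sfc(2^jr)\big).
\]

\begin{lemma}[Bottlenecks]\label{lem:neck}
Let $w\in\cW_R$. Suppose that a connected $R$-sheltered set $\alpha$ of diameter at most $r$ touches $P$ and $Q$. Then $\mu[P\lr Q]\ge\sfg(r,R)$.
\end{lemma}

\begin{proof}
Cut along $\alpha$ by (T2), and fix $z\in\alpha$. For each $\rho=2^jr\le R/4$, the new quad is admissible at scale $\rho$ whatever the values of the free spins, and the associated set $\Omega^*$ consists of free hexagons. Given all spins outside this set, it contains an open path from $P$ to $Q$ with probability at least $\sfc(\rho)$. The sets obtained for different $j$ are disjoint.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
Let $w\in\cW_R$ and $R\ge2r$. Let $Y$ be the set of $R$-sheltered hexagons that are joined to $Q$ by a path in $\Omega$ of diameter at most $r$. Then
\[
\mu[P\lr Q]\ge\sfg(r,R/2)\,\mu[P\lr Q\text{ or }P\lr Y].
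\]
\end{lemma}

\begin{proof}
Explore the quad as follows. Reveal the hexagon $u$ at the corner between $I$ and $P$. If $u$ is open and touches $Q$, or is not open and touches $O$, the crossing is decided and we stop. Otherwise pass to the component of $\Omega\setminus\{u\}$ touching $Q$ (if $u$ is open) or $O$ (if not). The edges of $u$ join $P$ in the first case and $I$ in the second, and other edges keep their labels. This is again a quad, and $P\lr Q$ holds in it if and only if it held before. Repeat. All edges added to $P$ are wired for the conditional measure.

For each $v\in Y$ fix a path $\alpha_v$ from $v$ to $Q$ of diameter at most $r$. Interrupt the exploration the first time the hexagon $u$ about to be revealed lies on some $\alpha_v$. The part of $\alpha_v$ from $u$ to $Q$ is then unrevealed, so it lies in the current quad. It touches the current arcs $P$ and $Q$, and it is $R/2$-sheltered. By Lemma~\ref{lem:neck}, the conditional probability of $P\lr Q$ is at least $\sfg(r,R/2)$.

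Suppose instead that the exploration ends, without interruption, with $P\not\lr Q$. It has then revealed a non-open path from $I$ to $O$ that avoids every $\alpha_v$. This rules out $P\lr Y$. So on the event on the right-hand side, the exploration either finds an open crossing or is interrupted.
\end{proof}

\begin{lemma}[Number of large loops]\label{lem:tight}
Let $\rho\ge100$, $w\in\cW_\rho$ and $G\supset B_\rho(z)$. The number $N$ of loops of diameter more than $\rho$ that meet $B_{\rho/10}(z)$ satisfies $\mu[N>8j]\le4(1-\sfc(\rho))^j$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Take $z=0$. Each such loop crosses, in the short direction, the rectangle $[-\frac\rho2,\frac\rho2]\times[\frac\rho8,\frac{3\rho}8]$ or one of its three rotations by right angles. Consider vertical crossings of the first rectangle.

Reveal the rightmost plus crossing $\beta$. To its left, reveal in turn the leftmost plus crossing $\beta_1$, the leftmost minus crossing $\beta_1'$ to the right of $\beta_1$, the next plus crossing $\beta_2$, and so on. If $\beta_i$ meets or is adjacent to $\beta$, then $\beta_i'$ does not exist. Otherwise the two enclose an unrevealed quad, with $I$ on the bottom side, $O$ on the top side, and $P,Q$ wired. It is admissible at scale $\rho$, with centre $0.9\rho$ below the midpoint of the bottom side. So $\beta_i'$ exists with conditional probability at most $1-\sfc(\rho)$.

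If $\beta_j'$ does not exist, the sign of successive crossings changes at most $2j$ times from left to right. At most $2j$ interfaces then cross the rectangle. A union bound over the four rectangles concludes.
\end{proof}

\section{Mixing without positive association}\label{sec:mix}

\subsection{Removing interactions one at a time}

Let $U\subset V$ be finite sets of hexagons and $f_1,\dots,f_N$ positive functions of the spins. Let $\mu^\tau$ be the measure proportional to $\prod_if_i$ on configurations equal to $\tau$ off $V$. Suppose we are given sets $D_i\subset S_i$ with the following property: $f_i$, and every $f_j$ with $j>i$ that involves a spin of $D_i$, depends only on the spins in $S_i$.

Call $i$ \emph{interior} if $S_i\subset V\setminus U$. For such $i$, the ratio
\[
\varrho_i:=\frac{\sum_{\sigma|_{D_i}}\prod_{j\ge i}f_j}{\sum_{\sigma|_{D_i}}\prod_{j>i}f_j}
\]
depends only on the spins in $S_i\setminus D_i$. Put $\delta_i:=\max\varrho_i/\min\varrho_i-1$.

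Say that $j$ \emph{descends} from $i$ if there is an increasing sequence of indices from $i$ to $j$ along which consecutive sets $S$ intersect. Let $\hat S_i$ be the union of $S_i$ and of the sets $S_j$ with $j$ descending from $i$. Let $\Gamma$ contain every non-interior index, and each interior index independently with probability $\min(1,2\delta_i)$. Finally, let $p$ be the probability that a chain of intersecting sets $\hat S_i$, $i\in\Gamma$, links $U$ to $\bbT\setminus V$.

\begin{lemma}\label{lem:remove}
For all $\tau,\tau'$ and $\zeta$, we have $\mu^{\tau'}[\sigma|_U=\zeta]\ge(1-p)\,\mu^\tau[\sigma|_U=\zeta]$.
\end{lemma}

\begin{proof}
Multiplying the $f_i$ by constants, we may assume that $\varrho_i=1+\phi_i$ with $0\le\phi_i\le\delta_i$. Let $Z(\zeta,\tau)$ be the sum of $\prod_if_i$ over the spins in $V\setminus U$, with $\zeta$ on $U$ and $\tau$ off $V$.

We expand this sum by treating $i=1,\dots,N$ in order. Call $i$ \emph{blocked} if it is not interior, or if $S_i$ meets $S_j$ for an earlier $j$ that is blocked or has failed. If $i$ is blocked, leave $f_i$ in place. If not, no factor left by the earlier steps involves $D_i$. Summing first over the spins in $D_i$, we may therefore replace $f_i$ by $1+\phi_i$ without changing the total. Split the sum in two, and say that $i$ \emph{fails} in the term containing $\phi_i$. In the end,
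\[
Z(\zeta,\tau)=\sum_HZ_H(\zeta,\tau),\qquad
Z_H(\zeta,\tau):=\sum_{\sigma|_{V\setminus U}}\ \prod_{i\in H}\phi_i\prod_{i\text{ blocked}}f_i\ \ge0,
\]
where $H$ runs over the possible sets of failed indices. Sample $H$ with probability proportional to $Z_H(\zeta,\tau)$. Since $\phi_i\le\delta_i$, the index $i$ fails with probability at most $\delta_i$ given the earlier steps.

We now exchange parts of two copies, as in disagreement percolation \cite{vdB}. Sample $H$ for $(\zeta,\tau)$ and, independently, $H'$ for $(\zeta',\tau')$. Consider the family made of $U$ and of the sets $S_i$ with $i$ failed or blocked in either copy. Let $K$ be the union of those members that are linked to $U$ by a chain of intersections within the family. By stochastic domination, $K\subset V$ with probability at least $1-p$.

On this event, exchange the elements $i$ of $H$ and $H'$ for which $S_i\subset K$. Blocking propagates only through intersections, so the resulting sets $\tilde H,\tilde H'$ are again possible, and the blocked indices inside $K$ are exchanged as well. The family is unchanged, so the map is an involution. Each $Z_H$ is the product of a sum over the spins in $K\setminus U$, which does not involve $\tau$, and a sum over the spins in $V\setminus K$, which does not involve $\zeta$. Hence
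\[
Z_H(\zeta,\tau)Z_{H'}(\zeta',\tau')=Z_{\tilde H}(\zeta',\tau)Z_{\tilde H'}(\zeta,\tau').
\]
It follows that $(1-p)Z(\zeta,\tau)Z(\zeta',\tau')\le Z(\zeta',\tau)Z(\zeta,\tau')$. Sum over $\zeta'$.
\end{proof}

\subsection{The input from the Ising model}

\begin{lemma}\label{lem:ising}
Let $x_0\in(1/\sqrt3,\sqrt3)$. There is $a>0$ such that the following holds for all large $d$. Consider the Ising model in $B_d(u)$ with edge-weight $x_0$ on an arbitrary subgraph of $\bbT$, and let $v$ be a neighbour of $u$. Changing the boundary condition changes the law of $(\sigma_u,\sigma_v)$ by at most $e^{-ad}$ in total variation.
\end{lemma}

\begin{proof}
This is Newman's comparison \cite{New}. Put $b:=1-\min(x_0,1/x_0)$. In the Edwards--Sokal coupling, place a bond with probability $b$ on each edge of the subgraph whose spins are equal (if $x_0\le1$) or opposite (if $x_0>1$). Given the other bonds, a bond is present with probability $0$, $b/(2-b)$ or $b$. The last value occurs only if its endpoints are already connected, the boundary counting as one vertex. By Holley's criterion, the bonds are dominated by the wired random-cluster measure $\varphi$ on $B_d(u)$ with parameters $b$ and $q=2$. The domination persists after revealing edges in a monotone coupling.

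Explore the boundary cluster of $\varphi$, coupling it monotonically with the bonds for both boundary conditions. Off this cluster, the two models have the same conditional law. The distance to be bounded is thus at most the $\varphi$-probability that $u$ or $v$ is connected to the boundary. The critical point of the Ising model on $\bbT$ is $1-b=1/\sqrt3$ \cite{Wan}, so $\varphi$ is subcritical. In the subcritical phase, the wired probability of connecting the centre of a ball to its boundary decays exponentially in the radius \cite[Theorem~1.2]{DRT}.
\end{proof}

\subsection{From crossing estimates to mixing}

\begin{proposition}\label{prop:mix}
Fix $x_0\in(1/\sqrt3,\sqrt3)$. Let $G,G'$ be finite sets containing $U^\ell$, let $w,w'\in\cW_\ell$, let $\tau,\tau'$ be arbitrary, and let $\cA$ depend on the spins in $U$.
\begin{itemize}
\item[(a)] If $(n,x)=(1,x_0)$, $\rho$ is large, $\ell=(\log\rho)^4$ and $\diam U\le10\rho$, then
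\[
\mu^\tau_{G,w}[\cA]\ge\tfrac12\,\mu^{\tau'}_{G',w'}[\cA].
\]
\item[(b)] For all $c,\eta,K>0$ there exist $\ep,\ell_0>0$ with the following property. Suppose that $|n-1|\le\ep$, $|x-x_0|\le\ep$, $\ell\ge\ell_0$, $\diam U\le K\ell$, and $\sfc(r)\ge c$ for all $r\in[100,\ell]$. Then
\[
\big|\mu^\tau_{G,w}[\cA]-\mu^{\tau'}_{G',w'}[\cA]\big|\le\eta.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $d$ be a large integer, $r_k:=10^kd^3$ for $k\ge0$, and $r_{-1}:=0$. Put $V:=U^{\ell/2}$ and $\theta:=\min(n,1/n)$. An integer $k^*$ with $r_{k^*}\le\ell/100$ will be fixed in Step~3. Let $\bar w$ equal $n$ on cycles of diameter at most $r_{k^*}$ and $1$ on the others. We first apply Lemma~\ref{lem:remove} to $\mu^\tau_{V,\bar w}$.

\medskip\noindent\textbf{Step 1: the factors.}
For $k=k^*,\dots,0$, in this order, tile the plane by square cells of side $r_k$. To each cell attach the factor $n^N$ \emph{of level $k$}. Here $N$ counts the loops of diameter in $(r_{k-1},r_k]$ whose lexicographically first vertex lies in the cell. Let $D$ and $S$ be the concentric squares of sides $5r_k$ and $13r_k$. List the factors of level $k$ in $14^2$ rounds, so that the sets $S$ within a round are disjoint.

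Last, list the factors $x^{\mathbf 1[\sigma_u\ne\sigma_v]}$ for neighbours $u,v$, with $D=B_d(u)$ and $S=B_{d+2}(u)$. They are arranged in $O(d^2)$ such rounds and counted as being of level $0$. We keep only the factors that involve a spin of $V$.

The sets $D_i,S_i$ have the required property. A descending sequence visits each round at most once. So there is an absolute constant $M\ge1$ such that $\diam\hat S_i\le Mr_k$ for every $i$ of level $k$.

\medskip\noindent\textbf{Step 2: the remainders are small.}
Let $\delta>0$. We claim that, choosing first $d$ and then $\ep$, we can make the sum of the $\delta_i$ over the interior factors of any one cell at most $\delta$. This is uniform in the level.

For an edge, $\varrho_i$ is the expectation of $x^{\mathbf 1[\sigma_u\ne\sigma_v]}$ in the Ising model on the later edges. At $x=x_0$, Lemma~\ref{lem:ising} gives $\delta_i\le Ce^{-ad}$. For fixed $d$ there are finitely many subgraphs and boundary conditions, so this persists, with a larger $C$, for small $\ep$. A cell of level $0$ contains $O(d^6)$ edges, so their total is small for large $d$. The loop factor of level $0$ has $N=O(d^6)$, so its $\delta_i$ tends to $0$ with $\ep$.

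Let $i$ have level $k\ge1$. The measures on $D_i$ proportional to $\prod_{j\ge i}f_j$ and to $\prod_{j>i}f_j$ are both of the form $\mu^\tau_{D_i,w}$ with $w\in\cW_{r_{k-1}}$. If $n<1$, then $\varrho_i$ is the expectation of $\theta^N$ under the second. If $n>1$, then $1/\varrho_i$ is the expectation of $\theta^N$ under the first. Cover the cell by a bounded number of boxes of radius $r_{k-1}/10$ and apply Lemma~\ref{lem:tight}. Under the hypothesis of (b), the tail of $N$ is bounded in terms of $c$ alone, for every boundary condition. Hence $\delta_i\to0$ as $\ep\to0$, uniformly in $i$. In case (a), these $\delta_i$ vanish.

\medskip\noindent\textbf{Step 3: long chains are unlikely.}
We use a recursion familiar from continuum percolation \cite{Gou}. Put $R_k:=10Mr_k$. Let $F_k(z)$ be the event that the sets $\hat S_i$, with $i\in\Gamma$ interior and of level at most $k$, link $B_{R_k}(z)$ to the complement of $B_{2R_k}(z)$. Put $p_k:=\sup_z\bbP[F_k(z)]$.

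The probability that such a set of level exactly $k$ meets $B_{2R_k}(z)$ is $O(\delta)$. If none does, $F_k(z)$ implies $F_{k-1}(z_1)\cap F_{k-1}(z_2)$. The points $z_1,z_2$ can be taken in fixed nets of bounded size on the squares of radii $1.2R_k$ and $1.8R_k$ around $z$, and the two events are then independent. So, for an absolute constant $C_1\ge1$,
\[
p_0\le C_1\delta,\qquad p_k\le C_1(p_{k-1}^2+\delta).
\]
If $4C_1^2\delta\le1$, then $p_k\le2C_1\delta$ for all $k$. In case (a) the term $\delta$ is absent for $k\ge1$, and $p_k\le4^{-2^k}$.

Let $k^*$ be the largest $k$ with $100R_k\le\ell$. The sets $\hat S_i$ with $i$ not interior lie within distance $R_{k^*}$ of $U\cup(\bbT\setminus V)$. A chain from $U$ to $\bbT\setminus V$ therefore produces $F_{k^*}(z)$ for some $z$ in a net at distance about $\ell/4$ from $U$. Thus
\begin{equation}\label{eq:p}
p\le C\,(1+\diam U/\ell)^2\,p_{k^*}.
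\end{equation}

In case (a), $2^{k^*}$ is at least a constant times $\ell^{0.3}=(\log\rho)^{1.2}$, so $p\le\frac12$ for large $\rho$. All weights coincide when $n=1$. Condition on the spins off $V$ and apply Lemma~\ref{lem:remove} to obtain (a).

\medskip\noindent\textbf{Step 4: the largest loops.}
In case (b), choose $\delta$ so that \eqref{eq:p} gives $p\le\eta/3$. Let $\tilde w$ be obtained from $w$ by giving weight $1$ to every cycle of diameter more than $r_{k^*}$ that borders $V$. Both weights lie in $\cW_{r_{k^*}}$. One of the measures $\mu^\tau_{G,w}$ and $\mu^\tau_{G,\tilde w}$ has a density proportional to $\theta^N$ with respect to the other, where $N$ is at most the number of such loops. Their total variation distance is at most the expectation of $1-\theta^N$ under the latter.

The ratio $\ell/r_{k^*}$ is bounded by an absolute constant. By Lemma~\ref{lem:tight}, the tail of $N$ is therefore bounded in terms of $c$ and $K$, and the distance is at most $\eta/3$ for small $\ep$. Given the spins off $V$, the measure $\mu^\tau_{G,\tilde w}$ is of the form $\mu^{\cdot}_{V,\bar w}$. The same applies to $(G',w',\tau')$, and Lemma~\ref{lem:remove} gives (b).
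\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:spin}}\label{sec:proof}

Fix scales $\ell,\lambda,m,\rho$ with
\[
m:=10^{-7}\rho,\qquad 100\le\ell,\qquad100\ell\le\lambda\le m/100,
\]
and put
\[
g:=\min\{\sfg(10\ell,\lambda/2),\ \sfg(3\lambda,m/2)\}.
\]
Let $w_*\in\cW_\rho$ equal $n$ on cycles of Euclidean diameter at most $2\rho$ and $1$ on the others. This interaction has finite range. By compactness and averaging, it has an infinite-volume Gibbs measure $\nu$ that is invariant under the automorphisms of $\bbT$ and under $\sigma\mapsto-\sigma$.

In the next two subsections we assume that, for some $\eta\ge0$,
\begin{equation}\label{eq:M}
\mu^\tau_{G,w}[\cA]\ge\tfrac12\nu[\cA]-\eta\tag{M}
\end{equation}
whenever $w\in\cW_\rho$, $\diam U\le10\rho$, $G\supset U^\ell$ and $\cA$ depends on the spins in $U$.

\subsection{Comparison with a symmetric measure}

The next two lemmas replace the comparison between boundary conditions.

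\begin{lemma}[One wired side]\label{lem:one}
Let $X$ be a finite set and $\Omega$ a quad disjoint from $X$. Work under $\nu[\,\cdot\mid\sigma|_X]$, regarding the hexagons off $X$ as free. Let $V$ be the set of hexagons joined to $Q$ by a path in $\Omega$ of diameter at most $5\ell$, and assume that none of them touches $P$. Let $S,\Sigma\subset\Omega$ be such that $\diam S\le10\rho$, the set $S\setminus V$ is at distance more than $\ell$ from $X$, and every hexagon of $S\setminus\Sigma$ adjacent to $V$ is $\lambda$-sheltered. Then
\[
\nu\big[P\lr Q\text{ or }P\lr\Sigma\ \big|\ \sigma|_X\big]\ge\tfrac g2\Big(\tfrac12\nu[\text{a plus path in $S$ joins $P$ to $V$}]-\eta\Big).
\]
\end{lemma}

\begin{proof}
The event on the right implies that a plus path in $S\setminus V$ joins $P$ to a neighbour of $V$. We may apply \eqref{eq:M} to the latter event, since the conditional measure is a mixture of measures $\mu^\tau_{G,w_*}$. The endpoint of the path lies in $\Sigma$, or in the set $Y$ of Lemma~\ref{lem:glue} with $r=10\ell$ and $R=\lambda$. One of these two cases carries at least half of the probability. In the second case, apply Lemma~\ref{lem:glue}.
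\end{proof}

\begin{lemma}[Two wired sides]\label{lem:two}
Let $\mu=\mu^\tau_{G,w}$ with $w\in\cW_\rho$. Let $U\subset\Omega$ be $m$-sheltered, with $\diam U\le10\rho$. Assume that no path in $\Omega$ of diameter at most $m$ joins $U$ to $I$. Then
\[
\mu[P\lr Q]\ge g^2\Big(\tfrac12\nu[\text{a plus path in $U$ joins $P$ to $Q$}]-\eta\Big).
\]
\end{lemma}

\begin{proof}
If a connected subset of $\Omega$ of diameter at most $3\lambda$ meets $U$ and touches both $P$ and $Q$, then Lemma~\ref{lem:neck} gives $\mu[P\lr Q]\ge g$. Assume that there is no such set.

Let $V_P$ be the union of the paths in $\Omega$ of diameter at most $3\ell$ from $U$ to $P$, and define $V_Q$ likewise. These two sets are disjoint and not adjacent. Put $U':=U\setminus(V_P\cup V_Q)$. The $\ell$-neighbourhood of $U'$ is contained in $\Omega\cap G$, as one sees by following a straight path from a hexagon of $U'$. Let $\cA$ be the event that a plus path in $U'$ joins a neighbour $u$ of $V_P$ to a neighbour of $V_Q$. The event in the statement implies $\cA$. By \eqref{eq:M}, it suffices to prove that $\mu[P\lr Q]\ge g^2\mu[\cA]$.

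The set $V_Q$ does not touch $I\cup P\cup O$. So the component $\Omega'$ of $\Omega\setminus V_Q$ touching $P$ is a quad, with arcs $I,P,O$ and a fourth arc $Q'$ running along $Q$ and $V_Q$. On $\cA$, an open path in $\Omega'$ joins $Q'$ to $u$. The hexagon $u$ is joined to $P$ by a path in $\Omega'$ of diameter at most $10\ell$. It is $\lambda$-sheltered in $\Omega'$, because our assumption prevents a path of diameter at most $\lambda$ from joining it to $Q'$. Lemma~\ref{lem:glue}, with the roles of $P$ and $Q'$ exchanged, shows that $P\lr Q'$ in $\Omega'$ with probability at least $g\,\mu[\cA]$.

On that event, $P$ is joined in $\Omega$ to $Q$ or to a neighbour of $V_Q$. Such a neighbour is $\lambda$-sheltered in $\Omega$, and is joined to $Q$ by a path of diameter at most $10\ell$. A second application of Lemma~\ref{lem:glue} concludes.
\end{proof}

\subsection{The Russo--Seymour--Welsh step}

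Let $h(a,b)$ be the infimum, over horizontal and vertical $a\times b$ rectangles, of the $\nu$-probability of a plus crossing in the direction of length $a$. Let $\cC_\rho$ be the event that a plus circuit in $B_{1.04\rho}\setminus B_{1.01\rho}$ surrounds $0$. Put
\[
q:=\min\{\nu[\cC_\rho],\ h(3\rho,\rho/100)\}.
\]

\begin{proposition}\label{prop:rsw}
There is an absolute constant $J\ge1$ such that \eqref{eq:M} implies
\begin{equation}\label{eq:rsw}
\sfc(\rho)\ \ge\ g^2\big(\tfrac12q-\eta\big)\ \ge\ (g/2)^J-J\eta.
\end{equation}
\end{proposition}

\begin{proof}
For the first inequality, apply Lemma~\ref{lem:two} to an admissible quad, with $G=\Omega^*$ and $U=\Omega^*\cap(B_{1.04\rho}(z)\setminus B_{1.01\rho}(z))$, and use \eqref{eq:circ}.

We turn to the second. By (T1) and symmetry, a lattice rhombus is crossed between two given opposite sides with $\nu$-probability $\frac12$. Since $\sqrt3<2$, this gives $h(a,2a)\ge\frac12$ for large $a$. Steps 1 and 2 below lengthen a rectangle, for $10^{-5}\rho\le a,b\le2\rho$. We describe horizontal crossings, in coordinates $(s,t)$ such that $\{s=0\}$ is an axis of symmetry of $\bbT$. The vertical case is the same, as $\bbT$ also has horizontal axes of symmetry.

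\medskip\noindent\textbf{Step 1: reflection.}
Let $\sfR:=[-a,a]\times[-b/10,b]$. With probability at least $h(a,b)$, the rectangle $[-a,-2\ell]\times[0,b]$ has a horizontal plus crossing. Reveal the highest one, $\gamma$, and let $X$ consist of $\gamma$ and the part of this rectangle above it. Let $\Omega$ be the component of $\sfR\setminus X$ containing the bottom of $\sfR$. Its arcs are as follows: $P$ is the right half of the bottom, $O$ is the left half, $Q$ runs up the left side and along $\gamma$, and $I$ is the rest.

Extend $\gamma$ horizontally to the axis, obtaining $\gamma^+$. Let $S$ be the part of $\sfR$ below $\gamma^+$ and its mirror image. The set $S$ is symmetric. By duality, with $\nu$-probability at least $\frac12$, a plus path in $S$ joins $P$ to the left side or to $\gamma^+$. Such a path reaches the set $V$ of Lemma~\ref{lem:one}.

We check the hypotheses of that lemma with $\Sigma:=\Omega\cap\{s\le-0.95a\}$. If a hexagon of $S$ is within distance $\ell$ of $X$, a straight path from it to $X$ stays to the left of the axis, and so meets $\gamma^+$. The hexagon therefore belongs to $V$. A hexagon of $S\setminus\Sigma$ adjacent to $V$ is close to $\gamma$, and far from the bottom and from the left side, so it is $\lambda$-sheltered.

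Let $\sfR':=[-0.95a,0.95a]\times[-b/10,b]$. Let $E$ be the event that a plus path in $\sfR'$ joins its left side to its right side or to the right half of its bottom. Both outcomes in Lemma~\ref{lem:one} imply $E$. Hence
\begin{equation}\label{eq:E}
\nu[E]\ge h(a,b)\cdot\tfrac g2\big(\tfrac14-\eta\big).
\end{equation}

\medskip\noindent\textbf{Step 2: joining $E$ to its mirror image.}
On $E$, reveal the lowest path $\gamma$ realizing it, and let $X$ consist of $\gamma$ and the part of $\sfR'$ below it. We want a horizontal plus crossing of $[-0.9a,0.9a]\times[-b/10,11b/10]$. If $\gamma$ meets $\{s\ge0.9a\}$, we have one.

Otherwise, let $\Omega$ be the component of $\big([-0.95a,0.95a]\times[-b/10,11b/10]\big)\setminus X$ containing the top. Let $P$ be the right side, $O$ the top, $Q$ the arc running down the left side and along $\gamma$, and $I$ the remaining part of the bottom. Take $S:=\Omega\cap\sfR'$ and $\Sigma:=\Omega\cap\{s\le-0.9a\}$.

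By convexity of $\sfR'$, a hexagon of $S$ within distance $\ell$ of $X$ belongs to $V$. A hexagon of $S\setminus\Sigma$ adjacent to $V$ is far from the top and from both vertical sides, so it is $\lambda$-sheltered. A path realizing the mirror image of $E$, followed from the right side, touches $Q$ before it leaves $S$. Lemma~\ref{lem:one} thus gives
\begin{equation}\label{eq:h}
h\big(\tfrac85a,\tfrac54b\big)\ge\nu[E]\cdot\tfrac g2\big(\tfrac12\nu[E]-\eta\big).
\end{equation}
Start from $a=3\rho\,(5/8)^{26}$ and $b=2a$, and apply \eqref{eq:E} and \eqref{eq:h} twenty-six times. As $(32/25)^{26}>600$, this bounds $h_1:=h(3\rho,\rho/100)$ from below.

\medskip\noindent\textbf{Step 3: circuits.}
Measure lengths in units of $\rho$. By \eqref{eq:M}, the rectangle $[-1.04,1.04]\times[1.02,1.03]$ and its reflection in the horizontal axis both have horizontal plus crossings with probability at least $h_1(\frac12h_1-\eta)$. Reveal the highest crossing of the first and the lowest crossing of the second. Between them lies an unrevealed quad $\Omega$, with $P,Q$ along the crossings and $I,O$ on the lines $s=\pm1.04$.

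Condition on all spins off $G:=\Omega\cap\{1.015\le s\le1.035\}$, and apply Lemma~\ref{lem:two} with $U:=\Omega\cap\{1.02\le s\le1.03\}$. The two crossings are joined inside $G$ with probability at least $g^2(\frac12h_1-\eta)$. Given this, the same holds on the left. The four paths together realize $\cC_\rho$.

\medskip
We started from the value $\frac12$. We then used, an absolute number of times, products of probabilities and the maps $y\mapsto\frac12y-\eta$ and $y\mapsto\frac g2y$. Lower bounds of the form $(g/2)^j-j\eta$ are preserved by these operations, with a larger $j$. This proves \eqref{eq:rsw}.
\end{proof}

\subsection{Induction on scales}

\begin{proposition}\label{prop:base}
If $n=1$ and $x=x_0\in(1/\sqrt3,\sqrt3)$, then $c_*:=\inf_{\rho\ge100}\sfc(\rho)>0$.
\end{proposition}

\begin{proof}
Let $\rho$ be large and $\ell:=(\log\rho)^4$. By Proposition~\ref{prop:mix}(a), \eqref{eq:M} holds with $\eta=0$. So $\sfc(\rho)\ge(g/2)^J$ for every allowed choice of $\lambda$.

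First take $\lambda=10^3\ell$, so that $g\ge\min\{\sfc(20\ell),\sfc(6\lambda)\}$. The nondecreasing function $u(\rho):=\sup_{100\le r\le\rho}\log(2/\sfc(r))$ then satisfies
\[
u(\rho)\le C+J\,u\big((\log\rho)^5\big)
\]
for large $\rho$. Finite energy gives $u(\rho)=O(\rho^2)$. Three applications of the inequality improve this to $u(\rho)=O\big((\log\log\log\rho)^{10}\big)$. In particular, for large $\rho$ we have $\sfc(r)\ge(\log\rho)^{-1/2}$ for all $r\in[100,\rho]$.

Now take $\lambda=\sqrt\rho$. Each of the two products defining $g$ has of order $\log\rho$ factors, so $g\ge\frac12$ for large $\rho$. Hence $\sfc(\rho)\ge4^{-J}$ for large $\rho$. Finite energy covers the remaining scales.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spin}]
We choose the constants in the following order.
\begin{enumerate}
\item Put $c:=\frac12\min(c_*,4^{-J})$ and $\eta:=4^{-J}/(2J)$.
\item Put $\lambda:=m/T$ and $\ell:=m/T^2$. Here $T=T(c)\ge100$ is so large that $g\ge\frac12$ whenever $\sfc\ge c$ on $[100,m]$.
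\item Take $\ep$ and $\ell_0$ from Proposition~\ref{prop:mix}(b), with $K:=10^8T^2=10\rho/\ell$.
\item Take $\rho_0$ such that $\ell\ge\max(\ell_0,100)$ for $\rho\ge\rho_0$.
\item Decrease $\ep$ so that $\sfc(\rho)\ge c_*/2$ for $\rho\in[100,\rho_0]$. This is possible because these scales involve only $O(\rho_0^2)$ free hexagons.
\end{enumerate}

Let $\rho>\rho_0$, and suppose that $\sfc\ge c$ on $[100,\rho/2]$. Then $g\ge\frac12$. By Proposition~\ref{prop:mix}(b), applied with $w'=w_*$,
\begin{equation}\label{eq:TV}
\big|\mu^\tau_{G,w}[\cA]-\nu[\cA]\big|\le\eta
\end{equation}
for all $G,w,\cA$ as in \eqref{eq:M}. In particular \eqref{eq:M} holds, and Proposition~\ref{prop:rsw} gives
\begin{equation}\label{eq:final}
\sfc(\rho)\ge g^2\big(\tfrac12q-\eta\big)\ge4^{-J}-J\eta\ge c.
\end{equation}
By induction, \eqref{eq:TV} and \eqref{eq:final} hold for all $\rho>\rho_0$.

The first item of the theorem follows from \eqref{eq:M} applied to $\cC_\rho$, and from finite energy for $\rho\le\rho_0$ (after decreasing $c$). The second item is Proposition~\ref{prop:mix}(b).
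\end{proof}

\subsection{Wrapping up the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For bounded $k$, \eqref{eq:main} follows from finite energy once both outcomes are possible. Two consecutive layers of opposite spins produce a loop around $0$, and erasing all loops contained in $A_k$ leaves none. So let $k$ be large. For $j=1,2,3$, put
\[
\rho_j:=(0.94+0.07j)k,\qquad\mathsf A_j:=B_{1.05\rho_j}\setminus B_{\rho_j}.
\]
These annuli are disjoint and contained in $\Lambda_{2k}\setminus\Lambda_k$.

\medskip\noindent\textbf{The lower bound.}
Write $\xi=\omega(\tau)$. The measure $\bbP^\xi_{A_k,n,x}$ is the image of a mixture of two spin measures on $\Lambda_{2k}\setminus\Lambda_k$, with boundary condition $\tau$ off $\Lambda_{2k}$ and $\pm\tau$ on $\Lambda_k$. By Theorem~\ref{thm:spin}, with probability at least $c^2$ there are a plus circuit in $\mathsf A_1$ and a minus circuit in $\mathsf A_3$. A loop around $0$ lies between them.

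\medskip\noindent\textbf{The upper bound.}
Let $\partial\omega$ be the union of the components of $\omega$ that have an edge outside $A_k$. On the event just considered, $\partial\omega$ does not border $\mathsf A_2$. Condition on a value of $\partial\omega$ with this property. Let $G\supset\mathsf A_2$ be the set of hexagons of $\Lambda_{2k}\setminus\Lambda_k$ not bordered by $\partial\omega$. Its complement has an inner and an outer component. Represent $\omega\setminus\partial\omega$ by spins equal to $+1$ on the outer component, and to a common random value $\varsigma$ on the inner one. Given $\varsigma$, the spins in $G$ have a law of the form $\mu^{\cdot}_G$. We use the measure $\nu$ of scale $\rho=\rho_2$.

We first show that $\varsigma=+1$ with probability at least $c$. Let $U:=B_{1.04\rho}\setminus B_{1.01\rho}$, and let $\cC$ be the set of configurations on $U$ with a circuit of constant sign around $0$. For $\zeta\in\cC$, let $\pi(\zeta)$ be the conditional probability of $\varsigma=+1$ given $\sigma|_U=\zeta$. No loop crosses the circuit, so the inside and the outside of $U$ are conditionally independent. Flipping all spins in and inside $U$ therefore gives $\pi(\zeta)+\pi(-\zeta)=1$. By \eqref{eq:TV}, the symmetry of $\nu$, and \eqref{eq:final}, the probability of $\varsigma=+1$ is at least
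\[
\sum_{\zeta\in\cC}\nu[\sigma|_U=\zeta]\,\pi(\zeta)-\eta=\tfrac12\nu[\cC]-\eta\ge c.
\]

Now condition on $\varsigma=+1$. Slit the component of $G$ containing $\mathsf A_2$ along the segment of the negative real axis that crosses $\mathsf A_2$. This gives a quad $\Omega$, with $I,O$ along the slit, and with $P,Q$ wired along the inner and outer components. Apply Lemma~\ref{lem:two} to the intersection of $\Omega$ with $[0,2.1k]\times[0,\rho/100]$. By \eqref{eq:final}, a plus path joins the two components with probability at least $c$, and then no loop in $A_k$ surrounds $0$. Altogether, this happens with probability at least $c^4$. So \eqref{eq:main} holds with $c^4$ in place of $c$ for large $k$.

\medskip\noindent\textbf{Gibbs measures.}
Apply the lower bound successively in disjoint annuli. It shows that under any Gibbs measure, and under any subsequential limit of finite-volume measures, infinitely many loops almost surely surround $0$. The same then holds for every hexagon, and there is no infinite path. For such a limit, the conditional distributions in a finite set are almost surely determined by a finite neighbourhood, so the limit is a Gibbs measure.

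If there were two Gibbs measures, there would be two mutually singular ones \cite[Theorem 7.7]{Geo}. But by the second item of Theorem~\ref{thm:spin}, any two Gibbs measures differ by at most $\frac12$ on every local event. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} V.~Beffara and D.~Gayet. Percolation without FKG. arXiv:1710.10644 (revised version).

\bibitem{vdB} J.~van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.}, 152:161--166, 1993.

\bibitem{CGHP} N.~Crawford, A.~Glazman, M.~Harel and R.~Peled. Macroscopic loops in the loop $O(n)$ model via the XOR trick. arXiv:2001.11977.

\bibitem{DMNS} E.~Domany, D.~Mukamel, B.~Nienhuis and A.~Schwimmer. Duality relations and equivalences for models with $O(N)$ and cubic symmetry. \emph{Nuclear Phys. B}, 190:279--287, 1981.

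\bibitem{DGPS} H.~Duminil-Copin, A.~Glazman, R.~Peled and Y.~Spinka. Macroscopic loops in the loop $O(n)$ model at Nienhuis' critical point. \emph{J. Eur. Math. Soc.}, 23:315--347, 2021.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.}, 189:75--99, 2019.

\bibitem{Geo} H.-O.~Georgii. \emph{Gibbs Measures and Phase Transitions}. De Gruyter, second edition, 2011.

\bibitem{GHZ} A.~Glazman, M.~Harel and N.~Zelesko. Planar percolation and the loop $O(n)$ model. arXiv:2508.20917.

\bibitem{GL} A.~Glazman and P.~Lammers. Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models. arXiv:2306.01527.

\bibitem{GM} A.~Glazman and I.~Manolescu. Uniform Lipschitz functions on the triangular lattice have logarithmic variations. arXiv:1810.05592.

\bibitem{Gou} J.-B.~Gou\'er\'e. Subcritical regimes in the Poisson Boolean model of continuum percolation. \emph{Ann. Probab.}, 36:1209--1220, 2008.

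\bibitem{KS} A.~Kemppainen and S.~Smirnov. Random curves, scaling limits and Loewner evolutions. \emph{Ann. Probab.}, 45:698--779, 2017.

\bibitem{New} C.~M.~Newman. Disordered Ising systems and random cluster representations. In \emph{Probability and Phase Transition}, pages 247--260. Kluwer, 1994.

\bibitem{Nie} B.~Nienhuis. Exact critical point and critical exponents of $O(n)$ models in two dimensions. \emph{Phys. Rev. Lett.}, 49:1062--1065, 1982.

\bibitem{OAI} OpenAI. Self-dual random-cluster interfaces below one. Preprint, github.com/openai/math, 2026.

\bibitem{PS} R.~Peled and Y.~Spinka. Lectures on the spin and loop $O(n)$ models. arXiv:1708.00058.

\bibitem{Tas} V.~Tassion. Crossing probabilities for Voronoi percolation. \emph{Ann. Probab.}, 44:3385--3398, 2016.

\bibitem{Wan} G.~H.~Wannier. Antiferromagnetism. The triangular Ising net. \emph{Phys. Rev.}, 79:357--364, 1950.

\bibitem{Wer} W.~Werner. Lectures on two-dimensional critical percolation. arXiv:0710.0856.

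\end{thebibliography}

\end{document}
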